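# Instance-Optimal Generalized Isotonic Regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to logarithmic factors, the local minimax risk at every isotonic vector on every partial order, and we give one fast algorithm that achieves it. The risk is governed by an explicit quantity $R(\theta)$: the sum over coordinates of the squared largest change allowed by an isotonic perturbation of unit length. The algorithm has squared error $O((R(\theta)+1)\log^6 n)$ at every $\theta$ and runs in time $O(m\log^3 n)$, for $n$ observations and $m$ comparable pairs. The constants depend on neither the order nor the dimension. The result covers squared, Huber, quantile, Poisson and Bernoulli losses. It extends to every closed convex constraint set that is closed under coordinatewise maxima and minima. By contrast, least squares and recursive partitioning with any stopping rule can lose a power of $n$, and so can block estimators.

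## 1 Introduction

In this paper, we ask how much overfitting in isotonic regression is unavoidable, and how to avoid the rest. Consider observations $(x_1,y_1),\ldots,(x_n,y_n)$, a partial order $\preceq$, and the constraints $\mathcal I=\{(i,j):x_i\preceq x_j\}$, with $m=|\mathcal I|\ge n$. Generalized isotonic regression estimates an isotonic vector $\theta\in\mathbb R^n$ by solving

$$\min\Big\{\sum_{i=1}^n f_i(\hat\theta_i):\ \hat\theta_i\le\hat\theta_j\ \ \forall (i,j)\in\mathcal I\Big\},\tag{1}$$

where $f_i$ is a convex loss built from $y_i$. Luss and Rosset (2014), extending Luss, Rosset and Shahar (2012), solve (1) by generalized isotonic recursive partitioning (GIRP). They observe that the solution can overfit badly with only a few covariates, and they regularize it by stopping the partitioning early. This leaves open what accuracy a regularized method could reach on a given order and a given signal.

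The question is well understood on a chain, where least squares adapts to the signal (Zhang 2002, Chatterjee, Guntuboyina and Sen 2015, Shang 2026). On grids of fixed dimension $d$, least squares is nearly minimax but adapts poorly when $d\ge3$ (Han et al. 2019). The block estimators of Fokianos, Leucht and Neumann (2020) and Deng and Zhang (2020) repair this on grids and near-uniform designs; see also Han and Zhang (2020). They average over order intervals, which on a general order can be too small to help.

For general convex constraints, Chatterjee (2014) characterizes the error of least squares at each signal. Neykov (2023) characterizes the worst-case minimax risk, using an estimator with no polynomial time guarantee. We know of no earlier result that identifies the local risk at each signal on an arbitrary order and attains it efficiently.

Our main contribution is such a result. For a constraint set $\Theta$ and $\theta\in\Theta$, let

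$$\omega_i(\theta)=\max\{|\theta'_i-\theta_i|:\ \theta'\in\Theta,\ \|\theta'-\theta\|\le1\},\qquad R(\theta)=\sum_{i=1}^n\omega_i(\theta)^2.\tag{2}$$

The number $\omega_i$ is a local version of the modulus of continuity of Donoho and Liu (1991). Cai, Low and Xia (2013) and Cai and Low (2015) use such local moduli as benchmarks for a single value of a univariate function. It accounts only for the difficulty of telling $\theta$ from one known alternative. We show that on every partial order the sum $R(\theta)$ nevertheless describes the whole problem:

- The minimax risk over the box of half-widths $\omega_i(\theta)$ around $\theta$ lies between $cR(\theta)/\log^2 n$ and $R(\theta)$ (Theorem 3).
- One algorithm, which does not know $\theta$, has risk at most $C(R(\theta)+1)\log^6 n$ at every $\theta$ (Theorem 2).

The algorithm does not solve (1). It evaluates one subgradient of each loss, so it also handles the nondifferentiable losses that the analysis of GIRP excludes. Table 1 lists examples.

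| Loss | Sufficient condition on the responses |
|---|---|
| Squared | Centered sub-exponential errors |
| $\delta$-Huber | Symmetric errors with $P(\lvert\varepsilon_i\rvert<\delta/2)$ bounded below |
| Absolute or quantile | Errors with the relevant quantile at $0$ and a bounded density that is bounded below near $0$ |
| Poisson or Bernoulli likelihood | Means in a compact subinterval of $(0,\infty)$ or $(0,1)$, rescaled to unit length |

*Table 1: Losses covered by Theorem 2. The conditions hold uniformly in $i$.*

Section 2 presents the algorithm and its guarantees and relates it to other estimators. Section 3 evaluates the bounds on three examples. The longer proofs are in the Appendix.

### 1.1 Definitions

Let $V=\{1,\ldots,n\}$ with $n\ge2$, and let $L=\lfloor\log_2n\rfloor+1$. We write $i\preceq j$ for $(i,j)\in\mathcal I$. The norm is Euclidean, and $\vee,\wedge$ denote coordinatewise maximum and minimum.

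A *convex lattice* is a nonempty closed convex set $\Theta\subseteq\mathbb R^n$ that is closed under $\vee$ and $\wedge$. Throughout, $\Theta$ is a known convex lattice. The *isotonic case* means that $\Theta$ consists of all isotonic vectors in $\mathbb R^n$, or of all those in $[0,1]^n$. More generally, any feasible system of inequalities $\alpha\theta_i\le\alpha'\theta_j+\alpha''$ with $\alpha,\alpha'\ge0$ defines a convex lattice. This includes weighted isotonic regression after rescaling, Lipschitz constraints on any metric space, and their combinations.

We write $\omega_i^+$ and $\omega_i^-$ for the largest increase and decrease of coordinate $i$ in (2), so that $\omega_i=\max(\omega_i^+,\omega_i^-)$. By convexity,

$$R(\theta)\ge\min\{1,\|\theta'-\theta\|^2\}\quad\text{for all }\theta'\in\Theta.\tag{3}$$

In particular, $R(\theta)\ge1/4$ in the isotonic case.

The losses $f_i$ are independent random convex functions, with right derivatives $f_i'$. We say that **Condition A** holds with a known constant $\kappa\ge1$ if there are known numbers $a_i$ such that $\theta_i\in[a_i,a_i+1]$ and, for all $t\in(a_i,a_i+1)$,

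$$Ef_i'(t)=c_i(t)(t-\theta_i)\ \text{ with }\ \kappa^{-1}\le c_i(t)\le\kappa,\qquad E\exp(|f_i'(t)|/\kappa)\le2.$$

When $\Theta\subseteq[0,1]^n$ we take $a_i=0$. The letters $c,C$ denote positive constants that depend only on $\kappa$.

## 2 Isotonic Regression by Two-Sided Covering

Section 2.1 derives the property of $R(\theta)$ on which the method rests. Sections 2.2 and 2.3 give the algorithm and its guarantees. Sections 2.4 and 2.5 compare it with other approaches.

### 2.1 The local complexity

For the isotonic cone, $\omega_i^+$ is the positive root $\omega$ of $\sum_{j\succeq i}(\theta_i+\omega-\theta_j)_+^2=1$. Let $A$ be any nonempty subset of $\{j:j\succeq i\}$, and let $\bar\theta_A$ be the mean of $\theta$ on $A$. A unit perturbation changes this mean by at most $|A|^{-1/2}$, so

$$\omega_i^+\le(\bar\theta_A-\theta_i)+|A|^{-1/2}.\tag{4}$$

A symmetric bound holds for $\omega_i^-$. Attaining $R(\theta)$ therefore means matching an oracle that knows, at each point, the best set of successors and the best set of predecessors to average over.

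For a general convex lattice, define

$$b_{vj}(t)=\inf\{\theta'_j:\ \theta'\in\Theta,\ \theta'_v\ge t\},\qquad\inf\emptyset=+\infty.$$

If $b_{vj}(t)>\theta_j$, then $\theta_v<t$, and we call $j$ a *witness* to this inequality. For the isotonic cone, a witness is simply an index $j\succeq v$ with $\theta_j<t$. The next lemma says that, with weight $\omega_j^2$ on index $j$, the witnesses have total weight at least one.

**Lemma 1.** *Let $\theta\in\Theta$ and $t>\theta_v+\omega_v$, and suppose that some $\theta'\in\Theta$ has $\theta'_v\ge t$. Then there is a unit vector $h$ such that $0\le h_j\le\omega_j$ for all $j$, and $b_{vj}(t)\ge\theta_j+h_j$ whenever $h_j>0$. In particular,*

$$\sum_{j:\ b_{vj}(t)>\theta_j}\omega_j^2\ge1.$$

**Proof.** The set $\{z\in\Theta:z\ge\theta,\ z_v\ge t\}$ is closed, closed under $\wedge$, and contains $\theta\vee\theta'$. Its point $z^*$ nearest to $\theta$ is therefore its least element. Since $z_v^*-\theta_v>\omega_v$, we have $\|z^*-\theta\|>1$.

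Put $h=(z^*-\theta)/\|z^*-\theta\|$. Convexity gives $\theta+h\in\Theta$, so $h_j\le\omega_j$. If $z\in\Theta$ and $z_v\ge t$, then $z\vee\theta\ge z^*$. For $h_j>0$ this forces $z_j\ge z_j^*\ge\theta_j+h_j$. ∎

### 2.2 The covering algorithm

The algorithm keeps an interval $[\ell_v,\ell_v+w]$ for each coordinate and repeatedly trims a fraction $\gamma$ from one end. The difficulty is to choose the end. GIRP chooses sides by optimizing over all upper sets, and there are enough of these to fit the noise. We use at most $n^2$ candidate groups at a time.

Let $X$ be the set of undecided indices, and put $t_v=\ell_v+2\gamma w$. The groups are

$$G_{ij}=\{v\in X:\ b_{vj}(t_v)\ge b_{ij}(t_i)\},\qquad i\in X,\ j\in V.\tag{5}$$

In the isotonic case we keep only pairs in $\mathcal I$, for which $G_{ij}=\{v\in X:v\preceq j,\ \ell_v\ge\ell_i\}$.

We first cover as much of $X$ as possible by groups whose values test low. By Lemma 1, few of the uncovered indices are very low, so their lower ends can be trimmed. We then do the same from above. An index covered from both sides stays undecided. One cover is low on average and the other is high on average, so their intersection is a small fraction of $X$, and we repeat on it.

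The parameters are

$$\gamma=\frac1{200\kappa^2},\quad\beta=\frac{\gamma}{2\kappa},\quad K=\Big\lceil\frac L\gamma\Big\rceil,\quad T=2KL(2L+1),\quad\tau=\frac{\kappa^2}{\beta}\log(2Tn^3),\quad w_k=(1-\gamma)^k.$$

Independently of the data and of each other, the indices become *targets* with probability $1/2$ and otherwise join one of $T$ *folds* uniformly at random. The folds are used in order, once each. An index is *spent* after its fold has been used.

**Algorithm 1: Cover$(X)$**

1. Form the groups (5), declare all pairs live, and set $U=X$.
2. For each phase $s=0,\ldots,2L$:
   - (a) Take the next fold $F$.
   - (b) Kill every live pair $(i,j)$ with $\sum_{v\in G_{ij}\cap U\cap F}f_v'(\ell_v+3\gamma w)<\tau/w$.
   - (c) Select each remaining live pair independently with probability $p_s=2^{s-2L}$. For each selected pair, mark the members of $G_{ij}\cap U$ as *covered*.
   - (d) Remove the covered indices and $F$ from $U$.
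3. Return $U$.

Doubling the selection probability keeps the overlap of the selected groups small. This device comes from parallel set cover algorithms (Berger, Rompel and Shor 1994, Grunau et al. 2020).

The *reflected* Cover is the same procedure applied to $-\Theta$ and the intervals $[-\ell_v-w,-\ell_v]$. Its summands are $-f_v'(\ell_v+w-3\gamma w)$.

**Algorithm 2: Two-sided covering**

1. Set $\ell_v=a_v$ for all $v$, and $A=V$.
2. For each scale $k=0,\ldots,K-1$:
   - (a) Set $w=w_k$, let $X$ be the unspent members of $A$, and reset $A=\emptyset$.
   - (b) Perform $L$ rounds of the following two steps, deleting spent indices from $X$ after each step.
     - Let $U$ be the output of Cover$(X)$. Add $\gamma w$ to $\ell_v$ for $v\in U$, and move $U$ from $X$ to $A$.
     - Let $U$ be the output of the reflected Cover$(X)$. Move $U$ from $X$ to $A$.
   - (c) The indices left in $X$ are *frozen* and are not refined further.
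3. Return $\hat\theta_v=\ell_v$ for every target $v$.

After scale $k$, each member of $A$ has the interval $[\ell_v,\ell_v+w_{k+1}]$, which lies inside its previous interval.

To estimate the other coordinates, run Algorithm 2 again with targets and non-targets exchanged, assigning the former targets to folds at random. We write $\hat\theta$ for the combined output. If a fit in $\Theta$ is required, projecting $\hat\theta$ onto $\Theta$ cannot increase the error.

### 2.3 Properties of the covering algorithm

The following is our main result.

**Theorem 2.** *For every convex lattice $\Theta$ and every $\theta\in\Theta$ for which Condition A holds,*

$$E\|\hat\theta-\theta\|^2\le C\,(R(\theta)+1)\,L^6.$$

*Each $f_i'$ is evaluated at most once. In the isotonic case the algorithm uses $O(mL^3)$ operations. For a polyhedral $\Theta$ it runs in polynomial time.*

For the converse, suppose that $y_i\sim P_{\theta_i}$ independently, where

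$$\int\sqrt{dP_s\,dP_t}\ge e^{-\kappa(s-t)^2}\tag{6}$$

for all parameter values $s,t$ in use. This holds for Gaussian responses and for the Poisson and Bernoulli models of Table 1. Let

$$N(\theta)=\{\theta'\in\Theta:\ |\theta_i'-\theta_i|\le\omega_i(\theta)\ \ \forall i\}.$$

**Theorem 3.** *Under (6), for every convex lattice $\Theta$ and every $\theta\in\Theta$,*

$$\frac{c\,R(\theta)}{L^2}\le\inf_{\tilde\theta}\ \sup_{\theta'\in N(\theta)}E_{\theta'}\|\tilde\theta-\theta'\|^2\le R(\theta).$$

This is the sense in which $\hat\theta$ is instance-optimal. At each $\theta$, its risk is within logarithmic factors of the best guarantee available to someone who is told the neighborhood $N(\theta)$ in advance.

With Gaussian noise, no starting intervals are needed, and we also obtain a statement that is uniform over balls.

**Corollary 4.** *Let $y\sim\mathcal N(\theta,I)$. There is an estimator $\hat\theta$, with the running time of Theorem 2, such that*

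$$E\|\hat\theta-\theta\|^2\le C(R(\theta)+1)L^7\quad\text{for all }\theta\in\Theta.$$

*Moreover, let $\theta^\circ\in\Theta$ and $0<\rho\le\infty$. Put $\mathcal B=\{\theta\in\Theta:\|\theta-\theta^\circ\|\le\rho\}$ and $R_{\mathcal B}=\min\{\rho^2,\sup_{\mathcal B}R\}$. The minimax risk over $\mathcal B$ lies between $cR_{\mathcal B}/L^2$ and $CR_{\mathcal B}L^7$, and either $\hat\theta$ or the constant $\theta^\circ$ attains the upper bound.*

Thus the same estimator is nearly minimax on every ball, except those on which ignoring the data is already nearly minimax.

Because a target's response is never read, the algorithm also predicts out of sample.

**Corollary 5.** *Let $(x_i,y_i)$ be i.i.d., with any covariate distribution. Let $\theta_i=g(x_i)$ for an isotonic $g$ with values in $[0,1]$, and suppose that Condition A holds given the covariates. Run Algorithm 2 with index $n$ forced to be a target. Then*

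$$E(\hat\theta_n-g(x_n))^2\le CL^6\,E[R(\theta)]/n.$$

**Proof.** Consider an unforced run. By exchangeability, index $n$ contributes a fraction $1/n$ of the expected squared error over the targets. It is a target with probability $1/2$. Now apply Theorem 2 and $R(\theta)\ge1/4$. ∎

### 2.4 Relations to other constrained estimators

The lattice property cannot be replaced by convexity alone. Take $e^{cn}$ sign vectors with pairwise inner products at most $n/2$, scale them by a small constant, and form their convex hull. At a vertex, every feasible direction $h$ satisfies $\|h\|_\infty\le4\|h\|/\sqrt n$, as one sees by taking its inner product with that vertex. Hence $R\le16$ at every vertex. Yet by Fano's inequality, every estimator has Gaussian risk of order $n$ at some vertex.

If running time is ignored, Lemma 1 gives fewer logarithms and allows a misspecified model. The argument samples coordinates with probabilities proportional to $\omega_j^2$, as in sensitivity sampling (Langberg and Schulman 2010).

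**Proposition 6.** *Let $\Theta\subseteq[0,1]^n$. There is an estimator $\tilde\theta$ such that, for $y\sim\mathcal N(\mu,I)$ and every $\mu\in\mathbb R^n$,*

$$E\|\tilde\theta-\mu\|^2\le\inf_{\theta\in\Theta}\big\{2\|\mu-\theta\|^2+C(R(\theta)+1)L^2\big\}.$$

**Proof.** We use the following result (Dalalyan and Tsybakov 2008, following Leung and Barron 2006). Given finitely many fixed vectors $g$ and positive weights $\pi_g$ with sum at most one, their average with weights proportional to $\pi_ge^{-\|y-g\|^2/4}$ has risk at most $\min_g\{\|g-\mu\|^2+4\log(1/\pi_g)\}$.

For $S\subseteq V$ and $z\in\{0,1/n,\ldots,1\}^S$, let $g$ be the greatest element of $\{\theta'\in\Theta:\theta_j'\le z_j\ \forall j\in S\}$, when this set is nonempty. Give it weight $2^{-|S|-1}(n^2+n)^{-|S|}$.

Fix $\theta\in\Theta$. Put each $j$ in $S$ independently with probability $\min(1,2\omega_j^2\log n)$, and let $z_j=\lceil n\theta_j\rceil/n$. Then $g\ge\theta$ and $E|S|\le2R(\theta)\log n$.

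Consider $t=\theta_v+\omega_v+1/n$. If no point of $\Theta$ reaches $t$ in coordinate $v$, then $g_v<t$. Otherwise take $h$ from Lemma 1. The set $\{j:h_j\ge1/n\}$ has $\sum\omega_j^2\ge1/2$, so $S$ meets it with probability at least $1-1/n$. When it does, $g_v<t$.

Averaging over $S$ gives $E\|g-\theta\|^2\le2R(\theta)+2$. Hence some $g$ satisfies $2\|g-\theta\|^2+4\log(1/\pi_g)\le C(R(\theta)+1)L^2$, which proves the claim. ∎

### 2.5 Regularization by early stopping

With squared loss, GIRP starts from the constant model $M_0$. Its first cut is an upper set $U$ that maximizes $\sum_{i\in U}(y_i-\bar y)$. Every later model $M_k$ fits group means on a partition refining $\{U,U^c\}$, and the last model solves (1). The noise fitted by the first cut therefore remains in all later models.

**Proposition 7.** *Let $\theta\in\{-1,0,1\}^n$ be isotonic, with sum zero and at least $n/2$ nonzero entries. Suppose that $\{i:\theta_i=0\}$ contains an antichain of size $W$, and let $y\sim\mathcal N(\theta,I)$. With probability at least $1-Cn/W^2$,*

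$$\min_k\|M_k-\theta\|^2\ge W^2/(9n).$$

**Proof.** Any constant fit has squared error at least $n/2$, which handles $M_0$.

Put $\varepsilon=y-\theta$. Let $U'$ consist of the indices with $\theta_i=1$, the indices strictly above some element of the antichain, and the elements of the antichain with $\varepsilon_i>0$. This is an upper set, and $\sum_{U'}\theta_i\ge\sum_U\theta_i$. Optimality of $U$ and $\bar y=\bar\varepsilon$ give

$$\sum_U\varepsilon_i\ge\sum_{U'}\varepsilon_i-n|\bar\varepsilon|.$$

The sum on the right has mean $W/\sqrt{2\pi}$ and variance at most $n$, and $n\bar\varepsilon$ has variance $n$. By Chebyshev's inequality, the right side is at least $W/3$ with the stated probability. For $k\ge1$, the entries of $M_k-\theta$ sum to $\sum_U\varepsilon_i$ over $U$. The Cauchy–Schwarz inequality finishes the proof. ∎

## 3 Performance evaluation

We compare the estimators analytically, under standard Gaussian noise. By Corollary 4, two-sided covering attains the third column of Table 2 up to a factor $O(\log^7n)$.

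| Order | Signal | Bound on $R(\theta)$ | Error of the comparison method |
|---|---|---|---|
| $\{0,1\}^d$ | $x_1+x_2-1$ | $4n^{0.59}$ | Every GIRP model: $\ge cn/\log n$ |
| Grid, fixed $d\ge3$ | Three slabs | $6(1+\log n)^d$ | Every GIRP model: $\ge c_dn^{1-2/d}$ |
| Three layers | $0$ | $3n^{3/4}$ | Block estimators: $\ge cn$ |

*Table 2: Total squared error in three examples, for large $n$.*

### 3.1 Product orders

Suppose that $\theta$ is constant on a box with side lengths $n_1,\ldots,n_d$. By (4), the box contributes at most $2\prod_k(1+1/2+\cdots+1/n_k)$ to $R(\theta)$.

On $\{0,1\}^d$, the signal $x_1+x_2-1$ is constant on four subcubes, so $R(\theta)\le8(3/2)^{d-2}\le4n^{0.59}$. Its zero set contains an antichain of size $cn/\sqrt d$, and Proposition 7 applies. With two relevant binary covariates among many, the best stopping point thus has mean squared error at least of order $1/\log n$. Two-sided covering achieves $O(n^{-0.4})$.

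On $\{1,\ldots,N\}^d$ with $N$ divisible by $3$, let $\theta$ equal $-1,0,1$ on the three thirds of the first coordinate. Some level set of the coordinate sum meets the middle third in at least $n/(3dN)$ points, and these form an antichain. This gives the second row. Block estimators already have polylogarithmic error in this example (Deng and Zhang 2020).

### 3.2 An order with small intervals

Take $D^2$ bottom clusters and $D^2$ top clusters, each an antichain of size $D$. For every pair of a bottom and a top cluster, add one middle point above the former and below the latter. At $\theta=0$, (4) gives $\omega_v^2\le1/D$ at each of the $D^4$ middle points. Hence $R(0)\le3D^3\le3n^{3/4}$.

A block estimate at $v$ lies between the max–min and the min–max of the averages of $y$ over order intervals $[i,j]$ with $i\preceq v\preceq j$. Here these intervals have at most three points.

For a middle point $v$, let $u$ be the largest response in its bottom cluster and $-u'$ the smallest in its top cluster. With probability tending to one, $u,u'\ge10$ and $|u-u'|\le1$. If also $3/2\le|y_v|\le2$, then both the max–min and the min–max equal $(y_v+u-u')/3$, which is at least $1/6$ in absolute value. The total risk is therefore of order $n$.

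## 4 Conclusion

The sum of squared local moduli measures the difficulty of isotonic regression at each signal on each partial order. Two-sided covering attains it up to logarithmic factors, for a wide range of losses, in time nearly linear in the number of constraints.

We have not optimized the logarithms or the constants, and we make no claim about performance at practical sample sizes. The main remaining question is whether a polynomial time estimator can satisfy an oracle inequality like Proposition 6, which would extend the algorithmic guarantee to misspecified models.

## 5 Appendix

### Theorem 2

**Proof.** The two runs have the same distribution, so it suffices to bound the squared error over the targets of one run. Put $Q=R(\theta)+1$. Steps 1–3 treat Cover and apply to the reflected Cover by symmetry. Within a call, write

$$\psi_v=f_v'(\ell_v+3\gamma w),\qquad \eta_v=c_v(\ell_v+3\gamma w)\,(\ell_v+3\gamma w-\theta_v).$$

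*Step 1: all tests are accurate with high probability.* Condition on the history before fold number $u$. This consists of the earlier folds, their losses and the earlier selections, and it determines every set $G=G_{ij}\cap U$ about to be tested.

Given this history, the unspent indices belong to $F$ independently with probability $q=1/(2T-u+1)\ge1/(2T)$. Their losses are independent of each other and of $F$, and retain their original laws. In particular, $\psi_v$ has conditional mean $\eta_v$.

For $|\lambda|\le1/\kappa$, the power series gives $e^{\lambda\psi}\le1+\lambda\psi+\lambda^2\kappa^2(e^{|\psi|/\kappa}-1)$. Condition A then yields

$$E\exp(\lambda\psi_v1\{v\in F\})\le\exp(q\lambda\eta_v+q\lambda^2\kappa^2).$$

Apply Chernoff's bound with $\lambda=\pm\beta w/\kappa^2$. Except with probability $2e^{-\beta\tau/\kappa^2}=1/(Tn^3)$,

$$\Big|\sum_{v\in G\cap F}\psi_v-q\sum_{v\in G}\eta_v\Big|\le q\beta w|G|+\frac\tau w.\tag{7}$$

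Call a test *accurate* if (7) holds. There are at most $Tn^2$ tests, so all are accurate with probability at least $1-1/n$.

*Step 2: few very low indices remain uncovered.* Suppose that the tests of a call are accurate, and let $U$ be its output. We claim that

$$|\{v\in U:\theta_v<\ell_v+\gamma w\}|\le CL^4Q/w^2.\tag{8}$$

At most $R(\theta)/(\gamma w)^2$ indices have $\omega_v>\gamma w$. Let $Y$ consist of the other indices counted in (8). Each $v\in Y$ has $t_v>\theta_v+\omega_v$. For $j\in V$, put

$$Y_j=\{v\in Y:b_{vj}(t_v)>\theta_j\}.$$

If $Y_j$ is nonempty, choose $i\in Y_j$ minimizing $b_{ij}(t_i)$. Then $Y_j\subseteq G_{ij}$. Every $v\in G_{ij}$ has $b_{vj}(t_v)>\theta_j$, hence $\theta_v<t_v$, hence $\eta_v\ge\gamma w/\kappa=2\beta w$.

The pair $(i,j)$ was never selected, because $i$ belongs to the output. The last phase selects every live pair, so $(i,j)$ was killed in some phase. The set $G$ tested in that phase contains $Y_j$, and (7) gives $q\beta w|G|-\tau/w<\tau/w$. Therefore

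$$|Y_j|\le\frac{4T\tau}{\beta w^2}\le\frac{CL^4}{w^2}\qquad\text{for every }j.$$

Now take $v\in Y$. If no point of $\Theta$ reaches $t_v$ in coordinate $v$, then $b_{v1}(t_v)=+\infty$ and $v\in Y_1$. Otherwise Lemma 1 gives $\sum_{j:v\in Y_j}\omega_j^2\ge1$. Summing over $v$,

$$|Y|\le|Y_1|+\sum_j\omega_j^2|Y_j|\le CL^4Q/w^2.$$

This proves (8).

*Step 3: few high indices are covered.* For $v\in X$, let $e_v$ be the distance from $\theta_v$ to $[\ell_v,\ell_v+w]$. Let $Z_v$ be the number of selected sets $G_{ij}\cap U$, over all phases of the call, that contain $v$. Thus $v$ is covered exactly when $Z_v\ge1$.

A set $G$ that passes an accurate test satisfies $\sum_{v\in G}(\eta_v+\beta w)\ge0$. Summing over the selected sets gives

$$\sum_{v\in X}Z_v(\eta_v+\beta w)\ge0.$$

By Condition A, $\eta_v+\beta w\le\kappa(4\gamma w+e_v)$ for every $v$. If $\theta_v\ge\ell_v+w/2$, then $\eta_v+\beta w\le-w/(4\kappa)$. Consequently, when the tests are accurate,

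$$|\{v\text{ covered}:\theta_v\ge\ell_v+w/2\}|\le4\kappa^2\sum_{v\in X}Z_v\Big(4\gamma+\frac{e_v}{w}\Big).\tag{9}$$

We next show, without assuming accuracy, that conditionally on the history before the call,

$$EZ_v\le3.\tag{10}$$

Let $d_s$ be the number of pairs with $v\in G_{ij}$ that are live after the tests of phase $s$. Let $B_s$ be the event that $v\in U$ at the start of that phase. Then $EZ_v=\sum_sE[1_{B_s}p_sd_s]$, and the term $s=0$ is at most $2^{-2L}n^2\le1$.

For $s\ge1$ we have $d_s\le d_{s-1}$ and $p_s=2p_{s-1}$. The event $B_s$ requires both that $B_{s-1}$ holds and that none of those $d_{s-1}$ pairs is selected in phase $s-1$. Hence

$$E[1_{B_s}p_sd_s]\le2E\big[1_{B_{s-1}}p_{s-1}d_{s-1}(1-p_{s-1})^{d_{s-1}}\big]\le2P(v\text{ is covered in phase }s-1).$$

The last inequality holds because $pd(1-p)^d$ is at most the probability that exactly one of $d$ pairs is selected. The events on the right are disjoint for different $s$, which proves (10).

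*Step 4: few indices are frozen.* Call an index *lost at scale $k$* if its interval contains $\theta_v$ before its trim at that scale but not afterwards. Each scale has $2L$ calls. By (8), as long as all tests are accurate, at most $CL^5Q/w_k^2$ indices are lost at scale $k$.

Fix a scale $k$ and write $w=w_k$. Let $X_r$ be the undecided set after $r$ rounds, and let $\mathcal E_r$ be the event that all tests of the run up to that moment are accurate. An index $v\in X_r$ has $e_v>0$ only if it was lost at some scale $k'<k$. In that case $e_v\le w_{k'}$, because its intervals are nested. Thus, on $\mathcal E_r$,

$$\sum_{v\in X_r}e_v\le\sum_{k'<k}\frac{CL^5Q}{w_{k'}}\le\frac{CL^5Q}{\gamma w}.$$

Every member of $X_{r+1}$ was covered in both calls of round $r+1$. If its true value is at least the midpoint of its interval, it is counted by (9) for the first call. Otherwise it is counted by the reflected version of (9) for the second call.

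Put $\nu_r=E[|X_r|1_{\mathcal E_r}]$. Using (9), $\mathcal E_{r+1}\subseteq\mathcal E_r$ and (10), we obtain

$$\nu_{r+1}\le96\kappa^2\gamma\,\nu_r+\frac{CL^5Q}{w^2}\le\frac{\nu_r}2+\frac{CL^5Q}{w^2}.$$

Since $\nu_0\le n<2^L$, it follows that $\nu_L\le CL^5Q/w_k^2$. This bounds the expected number of indices frozen at scale $k$, on the event that all tests are accurate.

*Step 5: the total error.* A target lost at scale $k$ has final error at most $w_k$. So does a target frozen at scale $k$ that was never lost. Every other target has error at most $w_K\le1/n$. Even when some test is inaccurate, each error is at most $1$. Therefore

$$E\sum_{v\text{ target}}(\hat\theta_v-\theta_v)^2\le\sum_{k<K}w_k^2\,\frac{CL^5Q}{w_k^2}+\frac1n+n\cdot\frac1n\le CL^6Q.$$

*Step 6: running time.* An index belongs to a fold in exactly one of the two runs, and its derivative is evaluated only when that fold is used.

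In the isotonic case, sort $X$ by $\ell_v$ at the start of each call. This orders all predecessor lists in $O(m+nL)$ operations. For fixed $j$, the groups $G_{ij}$ are suffixes of the list of $j$. All tests and removals in a phase therefore take $O(m)$ operations, and the total is $O(mL^3)$. Omitting the pairs outside $\mathcal I$ is harmless: Step 2 uses only pairs with $b_{ij}(t_i)>\theta_j$, and these belong to $\mathcal I$.

For a polyhedral $\Theta$, each $b_{vj}(t_v)$ is the value of a linear program, and each call needs at most $n^2$ of them. ∎

### Theorem 3

**Proof.** The constant estimator $\theta$ gives the upper bound. For the lower bound, we may assume by reflection that $\sum_v(\omega_v^+)^2\ge R(\theta)/2$.

For each $i$, take a vector attaining $\omega_i^+$ and let $\theta^i$ be its coordinatewise maximum with $\theta$. Then

$$\theta^i\in\Theta,\qquad\theta^i\ge\theta,\qquad\|\theta^i-\theta\|\le1,\qquad\theta_i^i=\theta_i+\omega_i^+.$$

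For $S\subseteq V$, put $\theta^S=\theta\vee\bigvee_{i\in S}\theta^i$. Each $\theta^i$ lies in $N(\theta)$, so $\theta^S$ does too. Also,

$$\|\theta^{S\cup\{i\}}-\theta^S\|\le\|\theta^i-\theta\|\le1.$$

Fix an estimator, and let $r_v(S)$ be its mean squared error in coordinate $v$ under $\theta^S$. By (6), the laws under $\theta^S$ and $\theta^{S\cup\{i\}}$ have Hellinger affinity at least $e^{-\kappa}$. The minimum of their densities therefore has integral at least $e^{-2\kappa}/2$. This gives Le Cam's two-point bound

$$r_v(S)+r_v(S\cup\{i\})\ge\tfrac14e^{-2\kappa}\big(\theta_v^{S\cup\{i\}}-\theta_v^S\big)^2.\tag{11}$$

Choose $k$ uniformly from $\{0,\ldots,L-1\}$. Given $k$, put each index in $S$ independently with probability $q=2^{-k-2}$. This one prior will serve for every coordinate.

Fix $v$. Sort the numbers $\theta_v^i-\theta_v$, $i\in V$, as $h_1\ge\cdots\ge h_n\ge0$, and set $h_j=0$ for $j>n$. Then $h_1=\omega_v^+$. The differences $\Delta_k=h_{2^k}-h_{2^{k+1}}$, $0\le k<L$, sum to $\omega_v^+$.

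Given $k$, let $H$ consist of the first $\min(n,2^{k+1}-1)$ indices in this ordering, and let $H'$ consist of the first $2^k$. Condition also on $S_0=S\setminus H$. For $i\in H'$,

$$\theta_v^{S_0\cup\{i\}}-\theta_v^{S_0}\ge\Delta_k.$$

Furthermore, $P(S\cap H=\emptyset)\ge1/2\ge|H'|q/2$, and $P(S\cap H=\{i\})\ge q/2$ for each $i\in H'$. By (11),

$$E[r_v(S)\mid k,S_0]\ge\frac q2\sum_{i\in H'}\big(r_v(S_0)+r_v(S_0\cup\{i\})\big)\ge\frac{e^{-2\kappa}}{32}\,\Delta_k^2.$$

The average of $\Delta_k^2$ over $k$ is at least $(\omega_v^+/L)^2$. Summing over $v$ shows that the Bayes risk is at least $e^{-2\kappa}R(\theta)/(64L^2)$. ∎

### Corollary 4

**Proof.** Draw $z\sim\mathcal N(0,I)$, and put $y'=y+z$ and $y''=y-z$. These are independent $\mathcal N(\theta,2I)$ vectors. Let $B=8\sqrt L$. Apply the algorithm to $\Theta/B$, with

$$a_i=y_i'/B-1/2,\qquad f_i(t)=(t-y_i''/B)^2/2,$$

and multiply its output by $B$.

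Except with probability at most $2ne^{-4L}\le2n^{-3}$, we have $\|y'-\theta\|_\infty\le B/2$. Given such a $y'$, Condition A holds with $\kappa=4$. By convexity, the moduli of $\Theta/B$ at $\theta/B$ are at most those of $\Theta$ at $\theta$. Theorem 2 then bounds the conditional risk by $CB^2L^6(R(\theta)+1)$.

On the exceptional event we still have $\|\hat\theta-y'\|_\infty\le B/2$. By the Cauchy–Schwarz inequality, this event contributes at most $CnL\cdot n^{-3/2}\le C$ to the risk. This proves the first claim.

For the upper bound on $\mathcal B$, the constant estimator $\theta^\circ$ has risk at most $\rho^2$. If $\sup_{\mathcal B}R<1$, then by (3) its risk is also at most $\sup_{\mathcal B}R$. If $\sup_{\mathcal B}R\ge1$, then $\hat\theta$ has risk at most $CL^7\sup_{\mathcal B}R$.

For the lower bound, fix $\theta\in\mathcal B$ and put $\alpha=\rho/(\rho+\sqrt{R(\theta)})$, with $\alpha=1$ when $\rho=\infty$. Since $\|\theta^S-\theta\|^2\le R(\theta)$, the vectors $(1-\alpha)\theta^\circ+\alpha\theta^S$ lie in $\mathcal B$. The proof of Theorem 3 applies to them with every difference multiplied by $\alpha$. It gives the lower bound

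$$\frac{c\,\alpha^2R(\theta)}{L^2}\ge\frac{c\min\{\rho^2,R(\theta)\}}{4L^2}.$$

Taking the supremum over $\theta\in\mathcal B$ completes the proof. ∎
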